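\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{Cutoff for the asymmetric exclusion process\\ in a closed box of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
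\maketitle

\begin{abstract}
We study the asymmetric simple exclusion process at positive density in the cube $\{1,\dots,N\}^d$, $d\ge2$, with zero-flux boundary condition. At equilibrium the particles lie below a hyperplane section of the cube, the free surface. For an asymmetry of order $N^{-\alpha}$, we prove total variation cutoff at time $\frac{d+1-\alpha}{2\lambda_1}N^2\log N$, where $\lambda_1$ is the first Neumann eigenvalue of the free surface. For $\alpha\in(0,1)$ this holds for every direction of the drift. For a fixed asymmetry it holds for all but countably many directions, and $\lambda_1$ then involves a Green--Kubo surface conductivity. The main step is to show that the free surface follows a linear heat equation at all amplitudes between the fluctuation scale and the macroscopic scale.
\end{abstract}

\tableofcontents

\section{Introduction}

Place $k$ particles in the cube $\Lambda=\{1,\dots,N\}^d$, with at most one particle per site. Fix a unit vector $\bn\in\R^d$, let $b=b_N>0$, and set $\beta=b\bn$ and $\rho(u)=(1+e^u)^{-1}$. The asymmetric simple exclusion process in $\Lambda$ has generator
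\[
\cL g(\eta)=\sum_{x,y\in\Lambda,\ |x-y|=1}\rho\big(\beta\cdot(y-x)\big)\,\eta_x(1-\eta_y)\big(g(\eta^{xy})-g(\eta)\big),
\]
where $\eta^{xy}$ is $\eta$ with the contents of $x$ and $y$ exchanged. The particles fall in the direction $-\bn$ and cannot cross the walls.

For $d=1$, density $1/2$ and $b\asymp N^{-\alpha}$, this is the model of weakly asymmetric bridges of Labb\'e~\cite{Lab}, whose hydrodynamic limit reaches equilibrium in a time of order $N^{1+\alpha}$. Our aim is to determine the time needed to reach equilibrium when $d\ge2$. We assume throughout that $d\ge2$, that $k/N^d\to\varrho\in(0,1)$, and that one of the following holds.
\begin{itemize}
\item[(W)] $b\to0$ and $b=N^{-\alpha+o(1)}$ for some $\alpha\in[0,1)$. The direction $\bn$ is arbitrary.
\item[(I)] $b$ is fixed and $\bn$ is not a multiple of a vector of $\Z^d$.
\item[(C)] $b$ is fixed and $\bn$ is a coordinate direction.
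\end{itemize}
In the last two cases we set $\alpha=0$. By symmetry we may suppose that $0\le n_1\le\dots\le n_d$.

\subsection{Invariant measure and free surface}

The dynamics is reversible with respect to $\mu(\eta)\propto\exp(-\sum_x\beta\cdot x\,\eta_x)$. The \emph{height} of a site is $u_x=\beta\cdot x-s_N$, where $s_N$ is chosen so that the densities $\rho_x=\rho(u_x)$ add up to $k$. If $\nu$ is the product measure with these densities, then $\mu$ is $\nu$ conditioned to have $k$ particles. Macroscopically, the cube is full below and empty above the \emph{free surface}
\[
\Sigma=\{z\in(0,1)^d:\ \bn\cdot z=z_*\},\qquad\text{where}\quad \big|\{z\in(0,1)^d:\bn\cdot z<z_*\}\big|=\varrho .
\]
Two scales will be used constantly:
\[
M=N^{d-1}/b,\qquad H=bN .
\]
About $M$ sites have a height of order one, and the largest height is of order $H$.

The conductivity of the surface is a symmetric matrix $\sigma$ on $\bn^\perp$. In cases (W) and (C) it is $\sigma=\frac12\mathrm{Id}$. In case (I), let $\nu^u$ be the product measure on $\{0,1\}^{\Z^d}$ with densities $\rho(u+\beta\cdot x)$. The infinite measure $\bar\nu=\int_\R\nu^u\,du$ is invariant under the shifts $\tau_x$. For $a\in\bn^\perp$ we set
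\begin{equation}\label{GK}
a\cdot\sigma a=\inf_g\sum_{i=1}^d\rho(\beta_i)\,\bar\nu\Big[\eta_0(1-\eta_{\be_i})\Big(a_i+\sum_{x\in\Z^d}\big(\tau_xg(\eta^{0\be_i})-\tau_xg(\eta)\big)\Big)^2\Big],
\end{equation}
where $g$ ranges over local functions. We will show that $\sigma$ is positive definite.

Let $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ be the Neumann eigenvalues of $-\Div(\sigma\nabla)$ on $\Sigma$, and let $\varphi_j$ be orthonormal eigenfunctions. They are bounded, and smooth in $\Sigma$. We regard $\varphi_0$ as a constant on $\R^d$. For $j\ge1$, we extend $\varphi_j$ by zero to the hyperplane of $\Sigma$, and then to $\R^d$ by making it constant along $\bn$.

\subsection{Motion of the free surface}

We observe the surface through the field
\[
Y(\phi)=\frac1{\sqrt M}\sum_{x\in\Lambda}\phi(x/N)(\eta_x-\rho_x),
\]
and we write $Y_t(\phi)$ for its value at time $tN^2$. A sequence $h=h_N$ is \emph{admissible} if $h\ge N^\delta$ for some $\delta>0$ and $h=o(MH^2)$. One should think of $h$ as the entropy of a surface whose heights have amplitude
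\[
A=\sqrt{h/M}.
\]
For such a surface, $Y$ is of order $\sqrt h$.

\begin{theorem}[Surface motion]\label{Th:motion}
Let $h$ be admissible, and let $j\ge1$ and $T,\eps>0$. There is $c>0$ such that, for $N$ large and every initial law $\iota\le e^h\mu$,
\[
\P_\iota\Big(\sup_{t\le T}\big|Y_t(\varphi_j)-e^{-\lambda_jt}Y_0(\varphi_j)\big|>\eps\sqrt h\Big)\le e^{-ch}.
\]
\end{theorem}

The statement covers displacements of the surface that are far smaller than its thickness ($A\ll1$), and displacements that are far larger ($A\gg1$). In case (I) the model is of non-gradient type. We use the framework of Varadhan~\cite{Var}, see also~\cite[Ch.~7]{KL}, together with the long jumps used by Quastel~\cite{Qua} and by Faggionato and Martinelli~\cite{FM} for lattice gases in a bounded random field. The differences are that our field is unbounded, that the reference measure $\bar\nu$ is infinite, and that all errors have to be small relative to $\sqrt h$.

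\subsection{Cutoff}

Let $T_{\rm mix}(\eps)$ be the first time at which, from every initial configuration, the law of the process is within total variation distance $\eps$ of $\mu$. Our main result is the following.

\begin{theorem}[Cutoff]\label{Th:cutoff}
In each of the cases {\rm(W)}, {\rm(I)} and {\rm(C)}, for every $\eps\in(0,1)$,
\[
\lim_{N\to\infty}\frac{T_{\rm mix}(\eps)}{N^2\log N}=\frac{d+1-\alpha}{2\lambda_1}.
\]
\end{theorem}

For a drift along an axis the limit is $(d+1-\alpha)/\pi^2$. For a weak drift in the square it is $(3-\alpha)|\Sigma|^2/\pi^2$, where $|\Sigma|$ is the length of the free surface. In general it depends on the density and on the direction of the drift.

Let us compare this with earlier work. On a segment, Benjamini, Berger, Hoffman and Mossel~\cite{BBHM} found the order of the mixing time at fixed asymmetry. Labb\'e and Lacoin~\cite{LL1,LL2} proved cutoff at the time of macroscopic equilibrium, which is of order $N^{1+\alpha}$ for $\alpha\in[0,1)$. Bufetov and Nejjar~\cite{BN} obtained the profile at fixed asymmetry. For the symmetric process, cutoff is due to Lacoin~\cite{Lac} on a segment, and was proved recently in higher dimensions by Chen~\cite{Chen} and by Hermon, Kozma and Salez~\cite{HKS}. For the asymmetric process in a closed domain with $d\ge2$, the closest result is that of Caputo and Martinelli~\cite{CM}, following~\cite{BCNS}: the spectral gap in a cylinder of width $N$ with a diagonal drift is of order $N^{-2}$. We know of no earlier determination of the mixing time in this setting, even up to a constant factor.

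The mechanism is not the one-dimensional one. The particles settle quickly, but the sediment is not level, and it can only flatten through currents along its surface. An uneven sediment has entropy up to $MH^2=N^{d+1-\alpha+o(1)}$, and this entropy decays at rate $2\lambda_1N^{-2}$. The proof has to follow this decay for a time $N^2\log N$, during which a hydrodynamic limit alone gives no information. We therefore complement Theorem~\ref{Th:motion} with an inequality saying that, at every amplitude, the entropy is carried by finitely many modes of the surface. The two statements can then be iterated. The splitting of the entropy into a coarse and a fine part is in the spirit of~\cite{GOVW}.

We do not treat a fixed asymmetry in the rational directions other than the axes. There the heights form a discrete set, and we expect the surface equation to be non-linear when $A$ is of order one.

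\medskip
Section~\ref{S:cutoff} states the entropy estimates and deduces Theorem~\ref{Th:cutoff}. These estimates are proved in Section~\ref{S:entropy}, and Theorem~\ref{Th:motion} is proved in Section~\ref{S:motion}. The Appendix contains a moving particle lemma and two logarithmic Sobolev inequalities.

\section{Cutoff}\label{S:cutoff}

From now on time is sped up by $N^2$, and all estimates are meant for $N$ large. Constants implied by $\lesssim$ and $\asymp$ depend only on $d$, $\bn$, $\varrho$ and $\sup_Nb_N$. We write $\chi=\rho(1-\rho)$ and $\chi_x=\chi(u_x)$, and $\|\phi\|$ is the norm of $\phi$ in $L^2(\Sigma)$. A \emph{column} is a line of sites parallel to $\be_d$. It has $O(1/b)$ sites in any unit interval of heights.

For a density $f$ with respect to $\mu$, we write $\E_f$ and $\P_f$ for the measure $f\mu$. For $f\geq0$ we set
\[
\Ent f=\mu[f\log f]-\mu[f]\log\mu[f],\qquad \cD=\cD(f)=N^2\mu\big[\sqrt f\,(-\cL)\sqrt f\,\big].
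\]
Along the dynamics, $\frac{d}{dt}\Ent f_t\le-4\cD(f_t)$.

We use two classical facts on a sum of independent Bernoulli variables with variance $W$. Its largest atom is of order $(1+W)^{-1/2}$, and if its mean is an integer then the mean is a mode~\cite{Dar}. In particular $\mu\le(N^d+1)\nu$.

\subsection{Typical sets}

Given an admissible $h$, a sequence of sets of configurations $\cG$ is \emph{typical} if $\mu(\cG^c)=O(e^{-3h})$. It suffices that $\nu(\cG^c)=O(e^{-4h})$. Finite intersections of typical sets are typical. Since the total jump rate is polynomial in $N$, a process started from $\iota\le e^h\mu$ stays in a typical set during a bounded time with probability at least $1-e^{-h}$.

\begin{lemma}\label{L:gauss}
Fix $p\ge1$ and a continuous $\psi\ge0$ on $[0,1]^d$ with $\|\psi\|>0$. Let $B\subset\Z^d$, possibly depending on $N$, have at most $p$ points, all satisfying $|\beta\cdot y|\le p$. For $x\in\Lambda$, let $X_x$ be a function of the configuration in $x+B$ with $|X_x|\le\psi(x/N)$. Then, for a constant $C_p$ independent of $\psi$, the set
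\[
\Big\{\Big|\sum_x(X_x-\nu[X_x])\Big|\le C_p\|\psi\|\sqrt{Mh}\Big\}
\]
is typical.
\end{lemma}

\begin{proof}
The $X_x$ split into at most $p^2$ families of independent variables, so we may assume independence. Each $X_x$ is constant outside an event of probability $O(e^{-|u_x|})$. With $t=|s|\psi(x/N)$, this gives
\[
\log\nu\big[e^{s(X_x-\nu[X_x])}\big]\le C_p\,(t^2\wedge t)\,\big(1\wedge e^{2t-|u_x|}\big).
\]
Take $|s|=A/\|\psi\|$, which is $o(H)$. For fixed $\eps>0$ the sites with $|u_x|\ge\eps H$ contribute $o(1)$. On the rest of a column $\psi$ is nearly constant, and for constant $t$ the right side sums to $O(t^2/b)$ over a column. The total is therefore at most $C_ps^2M\|\psi\|^2=C_ph$, and Markov's inequality concludes.
\end{proof}

A \emph{test function} is a bounded function on $[0,1]^d$ that is continuous at almost every point of $\Sigma$. Its absolute value lies below a continuous function of almost the same norm. Hence, for a test function $\phi$, $\eps>0$ and $J\ge1$, the sets
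\begin{equation}\label{typY}
\big\{|Y(\phi)|\le(C\|\phi\|+\eps)\sqrt h\big\}\quad\text{and}\quad\Big\{\sum_{j\le J}Y(\varphi_j)^2\le C_1h\Big\}\quad\text{are typical.}
\end{equation}
The second claim follows from the first by taking a $\frac12$-net of the unit sphere. The constant $C_1$ does not depend on $J$.

\begin{proposition}[Entropy estimates]\label{P:ent}
There is a constant $C_2$ such that the following holds.
\begin{itemize}
\item[(a)] Let $h$ be admissible, suppose that $A$ converges in $[0,\infty]$, and let $\eps>0$. There are $J\ge1$ and a typical set $\cG$ such that every density $f$ supported in $\cG$ satisfies
\[
\Ent f\le\eps(\cD+h)+C_2\,\E_f\sum_{j\le J}Y(\varphi_j)^2 .
\]
\item[(b)] There are $\delta_0>0$ and a set $\cG$, typical for $h=N^{\delta_0}$, such that $\Ent f\le C_2\cD+o(1)$ uniformly over densities supported in $\cG$.
\item[(c)] If a sequence of densities satisfies $\cD=o(MH^2)$, then $\E_f[-\log\mu(\eta)]=o(MH^2)$.
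\end{itemize}
\end{proposition}

\subsection{Proof of Theorem~\ref{Th:cutoff}}

Let $Z$ be the vector $(Y(\varphi_j):\lambda_j=\lambda_1)$, and let $\lambda'$ be the smallest eigenvalue larger than $\lambda_1$.

\begin{proposition}\label{P:step}
There is $C_3$ such that the following holds for all fixed $T\ge1$ and $z>0$, and all admissible $h$. If $\iota\le e^h\mu$ and $\iota(|Z|^2>zh)\le e^{-h}$, then the law at time $T$ is within distance $1/N$ of a probability measure $\iota'\le e^{h'}\mu$, where
\[
h'=C_3\big(ze^{-2\lambda_1T}+e^{-2\lambda'T}\big)h .
\]
\end{proposition}

\begin{proof}
Arguing along subsequences, we may assume that $A$ converges. Apply Proposition~\ref{P:ent}(a) with $\eps=e^{-2\lambda'T}$, and set
\[
h_1=2\big(ze^{-2\lambda_1(T-1)}+C_1e^{-2\lambda'(T-1)}\big)h,\qquad\cG'=\cG\cap\Big\{\sum_{j\le J}Y(\varphi_j)^2\le h_1\Big\}.
\]
By Theorem~\ref{Th:motion} and \eqref{typY}, the process stays in $\cG'$ during $[T-1,T]$ with probability $1-O(e^{-ch})$.

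Every $f\ge0$ supported in $\cG'$ satisfies $\Ent f\le\eps\cD(f)+B\mu[f]$, with $B=\eps h+C_2h_1$. Let $P'_t$ be the semigroup killed outside $\cG'$, and let $p(t)=1+e^{4(t-1)/\eps}$. Gross's computation~\cite{Gro} gives $\frac d{dt}\log\|P'_tf\|_{p(t)}\le Bp'(t)/p(t)^2$, whence $\|P'_1f\|_2\le e^B\|f\|_{p(0)}$. The density at time $T-1$ is at most $e^h$, so its $L^{p(0)}$ norm is at most $\exp(e^{-4/\eps}h)\le e^{\eps h}$.

The surviving part of the law at time $T$ thus has a density of $L^2$ norm at most $e^{h_2}$, where $h_2=2\eps h+C_2h_1$. The set on which this density exceeds $e^{3h_2}$ has mass at most $e^{-h_2}$. We remove it and normalise.
\end{proof}

Since they hold for every admissible sequence, Theorem~\ref{Th:motion} and Proposition~\ref{P:step} hold uniformly over $N^\delta\le h\le h_0$, for any $\delta>0$ and any $h_0=o(MH^2)$.

\begin{proof}[Proof of the upper bound]
The initial entropy is at most $\log(1/\min\mu)\lesssim N^dH=MH^2$. Hence $\cD(f_t)=o(MH^2)$ at some time $t\le\sqrt{\log N}$. By Proposition~\ref{P:ent}(c) and Markov's inequality, the law at this time is within $o(1)$ of a law bounded by $e^{h_0}\mu$, with $h_0=o(MH^2)$. This is uniform over the initial configuration.

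Fix $T$ large and $\delta<\delta_0$. By \eqref{typY}, Proposition~\ref{P:step} always applies with $z=C_1$. Each application multiplies $h$ by at most $Ce^{-2\lambda_1T}$, with $C$ independent of $T$. After a further time
\[
\frac{T}{2\lambda_1T-\log C}\,(d+1-\alpha+o(1))\log N,
\]
the law is therefore within $o(1)$ of a law $\iota\le e^{N^\delta}\mu$.

Let now $f_t$ be the density of the process started from $\iota$, and let $\cG$ be as in Proposition~\ref{P:ent}(b). The mass of $f_t\one_{\cG^c}$ is smaller than any power of $N$, and hence so are its entropy and $\cD(f_t\one_{\cG^c})$. Since $\Ent$ is subadditive, $\Ent f_t\le2C_2\cD(f_t)+o(1)$. It follows that $\Ent f_t\le N^\delta e^{-2t/C_2}+o(1)$, which vanishes at $t=C_2\delta\log N$. We apply Pinsker's inequality, then let $T\to\infty$ and $\delta\to0$.
\end{proof}

\begin{proof}[Proof of the lower bound]
Fix a small $\delta>0$, so that $A_0=HN^{-\delta/2}\to\infty$. Choose balls $B_\pm\subset\Sigma$ on which $\pm\varphi_1\ge c>0$. Fill the $k$ lowest sites. The highest of them has height $O(1)$, and $\sum_x|\eta_x-\rho_x|\lesssim M$. Then move $\lfloor c'A_0M\rfloor$ particles from heights in $[-A_0,-A_0/2]$ below $NB_-$ to heights in $[A_0/2,A_0]$ above $NB_+$. The resulting configuration $\eta$ satisfies
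\[
|Z(\eta)|^2\asymp MA_0^2,\qquad-\log\mu(\eta)\le-\log\nu(\eta)\lesssim MA_0^2 .
\]
Let $\mathcal K(\zeta)$ be the set of probability measures $\iota\le e^{K\zeta^2}\mu$ carried by $\{\zeta\le|Z|<2\zeta\}$. We choose $K\ge21C_3$ so that the Dirac mass at $\eta$ lies in $\mathcal K(|Z(\eta)|)$. We then take any $T\geq1$ such that $Ke^{-2\lambda'T}\le e^{-2\lambda_1T}\le1/4$.

Let $\iota\in\mathcal K(\zeta)$, with $N^\delta\le\zeta^2\le|Z(\eta)|^2$. Proposition~\ref{P:step}, with $h=K\zeta^2$ and $z=4/K$, gives $h'\le5C_3\zeta^2e^{-2\lambda_1T}$. By Theorem~\ref{Th:motion}, all but $O(1/N)$ of the mass of $\iota'$ lies in the three sets
\[
\{\zeta'\le|Z|<2\zeta'\},\qquad\zeta'\in\{\tfrac12,1,2\}\,\zeta e^{-\lambda_1T}.
\]
We condition $\iota'$ on each of these sets, discarding those of mass less than $1/N$. Since $h'+\log N\le K\zeta'^2$, the law at time $T$ is within $O(1/N)$ of a mixture of elements of the classes $\mathcal K(\zeta')$.

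We can repeat this step $\lfloor(d+1-\alpha-3\delta)\log N/(2\lambda_1T+2\log2)\rfloor$ times. At the end $|Z|^2\ge N^\delta$ with probability $1-o(1)$, whereas $\mu(|Z|^2\ge N^\delta)\to0$ by \eqref{typY}. We let $T\to\infty$ and $\delta\to0$.
\end{proof}

\section{Entropy estimates}\label{S:entropy}

Let $x\ne y$, and let $\xi$ be a configuration of $k-1$ particles outside $\{x,y\}$. We write $\xi x$ for $\xi\cup\{x\}$, and we set
\begin{equation}\label{grad}
\nabla_{xy}g(\xi)=g(\xi y)-g(\xi x),\qquad\mu_{xy}(\xi)=\frac{\mu(\xi x)\mu(\xi y)}{\mu(\xi x)+\mu(\xi y)} .
\end{equation}
The norm $\|\nabla_{xy}g\|_p$ is that of $L^p(\mu_{xy})$. An edge $e=(x,x+\be_i)$ is \emph{discordant} if exactly one of its ends is occupied. Given a density $f$, let $m_e=\P_f(e\text{ is discordant})$ and $D_e=\|\nabla_e\sqrt f\|_2^2$. Then
\[
\cD=N^2\sum_eD_e,\qquad\|\nabla_ef\|_1\lesssim\sqrt{D_em_e}.
\]
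For any two sites, the current
\begin{equation}\label{current}
J_{xy}=\tfrac12(\eta_x-\eta_y)-\tfrac12\tanh\Big(\frac{u_y-u_x}2\Big)(\eta_x-\eta_y)^2
\end{equation}
satisfies $\nu[J_{xy}]=0$ and $\E_fJ_{xy}=-\mu_{xy}[\nabla_{xy}f]$. For neighbours, it is the net jump rate from $x$ to $y$.

Let $\gamma_{xy}=x+\gamma_{0,y-x}$ be a shortest lattice path that stays within distance $\sqrt d$ of the segment $[x,y]$. By Lemma~\ref{L:move}, for $p\in\{1,2\}$,
\begin{equation}\label{move}
\|\nabla_{xy}g\|_p\lesssim\sum_{e\in\gamma_{xy}}\|\nabla_eg\|_p,\qquad\text{hence}\qquad\sum_x\|\nabla_{x,x+v}g\|_p^p\lesssim|v|^p\sum_e\|\nabla_eg\|_p^p .
\end{equation}
Finally, if $u_x\ge u_y$, then $\mu(\xi x)=e^{u_y-u_x}\mu(\xi y)\le2\mu_{xy}(\xi)$, so that
\begin{equation}\label{inv}
\P_f(\eta_x=1,\eta_y=0)\le e^{u_y-u_x}\,\P_f(\eta_y=1)+2\|\nabla_{xy}f\|_1 .
\end{equation}

\subsection{Bounds on the surface}

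Set $\theta_0=1+2\sqrt d\sup_Nb_N$. A \emph{defect} is a particle of positive height or a hole of non-positive height. Let $E_R$ be the sum of $|u_x|$ over the defects with $|u_x|\ge R$. We write $u_e$ for the height of the first end of $e$.

\begin{lemma}\label{L:surface}
For every density $f$, every cube $B\subset\Lambda$ of side $\ell\ge2$ and every $R\ge\theta_0$,
\[
\sum_{e\subset B}m_e\lesssim\frac{\ell^{d-1}}b+\frac{\cD}{H^2},\qquad\sum_{|u_e|\ge3R}u_e^2\,m_e\lesssim\E_fE_R+\cD .
\]
\end{lemma}

\begin{proof}
Let $e$ and $e'$ share an end. If $e$ is discordant and $e'$ is not, the exchange along $e$ makes $e'$ discordant. Therefore
\begin{equation}\label{adjacent}
m_e\lesssim m_{e'}+D_e .
\end{equation}
For $e=(x,x+\be_i)$, \eqref{current} gives
\begin{equation}\label{balance}
\tanh(\beta_i/2)\,m_e=\E_f[\eta_x-\eta_{x+\be_i}]+O\big(\sqrt{D_em_e}\big).
\end{equation}
Sum this along the columns of $B$. The first term on the right telescopes, and the Cauchy--Schwarz inequality gives the first bound for the edges parallel to $\be_d$. The other edges follow from \eqref{adjacent}.

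For the second bound, it suffices by particle-hole symmetry to treat positive heights. Let $q(x)=(u_x-2R)_+^2$ and $S=\sum_xq(x)\sum_{e\ni x}m_e$. Sum \eqref{balance} over all edges, giving the weight $q(x)(x_i-1)/N$ to $(x-\be_i,x)$. After summation by parts, the coefficient of $\E_f\eta_x$ is at most $Cb\,u_x\one_{u_x\ge R}$. Indeed $u_x\lesssim bN$, the weight vanishes at $x_i=1$, and the boundary term at $x_i=N$ is non-positive. The error terms add up to $O(b\sqrt{S\cD})$.

If $u_x\ge0$, then $\beta_i(x_i-1)/N\gtrsim b$ for some $i$. On the left side, some edge at $x$ therefore has a coefficient $\gtrsim b\,q(x)$. With \eqref{adjacent} and $q\lesssim N^2$, we obtain $S\lesssim\E_fE_R+\sqrt{S\cD}+\cD$, and the bound follows.
\end{proof}

\begin{lemma}\label{L:far}
Let $h$ be admissible and $\eps>0$. If $K$ is large enough and $R=K(1+A+|\log A|)$, then $Me^{-R}\le\eps h$, the set $\{E_{R/9}\le Ch\}$ is typical for a constant $C$, and every density supported in this set satisfies $\E_fE_R\le\eps(h+\cD)$.
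\end{lemma}

\begin{proof}
Let $R'=R/9$. For $K$ large we have $Me^{-R'/2}\le(\eps\wedge1) h$. Since $\log\nu[e^{E_{R'}/2}]\lesssim Me^{-R'/2}$, the first two claims follow.

For the third we again treat positive heights. Fix $\delta\le1/4$, and let $z$ be uniform among the $\gtrsim R'M$ sites with height in $[-R',0]$. For $u_x\ge R$, let $y$ be a site nearest to $(1-\delta)x+\delta z$. If $K$ is large, the heights along $\gamma_{xy}$ lie in $[u_x/2,2u_x]$, and $u_y\le u_x-\delta R/2$.

There are $O(h/R')$ particles above height $R'$, and the map $z\mapsto y$ is $O(\delta^{-d})$-to-one. So $y$ is occupied for a proportion $O(\delta^{-d}K^{-2})\le1/2$ of the sites $z$. By \eqref{inv} and \eqref{move}, $\P_f(\eta_x=1)$ is at most a constant times the average over $z$ of
\[
e^{-\delta R/2}\,\P_f(\eta_y=1)+\sum_{e\in\gamma_{xy}}\sqrt{D_em_e}.
\]
For fixed $z$, each site $y$ arises from $O(1)$ sites $x$, and each edge from $O(\delta N)$ sites $x$. Multiplying by $u_x$, summing, and using Lemma~\ref{L:surface}, we get
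\[
\E_fE_R\lesssim e^{-\delta K/2}h+\delta\sqrt{\cD(h+\cD)} .
\]
We choose $\delta$ small, and then $K$ large.
\end{proof}

\subsection{Proof of Proposition~\ref{P:ent}}

Let $\eps>0$, and let $K$ and $R$ be given by Lemma~\ref{L:far}. Note that $R=o(H)$. Take a maximal $r$-separated subset of $\Sigma$, where $r>0$ is small and will be chosen later. Let $Q$ range over its Voronoi regions in $\R^d$, with ties broken by a fixed order. Set
\[
S_Q=\{x\in\Lambda\cap NQ:\ |u_x|<R\},\qquad V=r^{d-1}M .
\]
By convexity, the part of $(0,N]^d\cap NQ$ where $|u|\le rH$ has diameter $O(rN)$ and contains a ball of radius $\gtrsim rN$ centred at height zero. Thus $S_Q$ is a cell of size $rN$ in the sense of Appendix~\ref{A:lsi}, with constants independent of $r$. There are $O(r^{1-d})$ cells.

Let $\mathcal F$ be generated by the configuration outside the cells and by the number of particles in each cell. Given $\mathcal F$, the measure $\mu$ is a product of canonical measures $\mu_Q$ on the cells. By the chain rule and tensorisation,
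\begin{equation}\label{chain}
\Ent f\le\Ent\mu[f|\mathcal F]+\sum_Q\mu\big[\Ent_{\mu_Q}f\big].
\end{equation}
Below, $f$ is supported in the intersection of all the typical sets that we introduce.

\medskip\noindent\emph{The coarse entropy.}
The first term of \eqref{chain} is at most $\E_f[-\log\nu(\text{atom of }\eta)]$. The sites outside the cells contribute $E_R+O(Me^{-R})$ to this logarithm.

Let $\Delta_Q=\sum_{S_Q}(\eta_x-\rho_x)$ and $W(t)=\sum_{S_Q}\chi(u_x-t)$, so that $W(t)\asymp V(1\wedge e^{R-|t|})$. Define $s\in[-\infty,\infty]$ by $\Delta_Q=\int_0^sW(t)dt$. After tilting by $s$, the observed number of particles is the mean, and hence a mode. The contribution of $S_Q$ is therefore at most
\[
\int_0^stW(t)dt+\log(|S_Q|+1)\lesssim V(|s|\wedge R)^2+\log N\lesssim\Delta_Q^2/V+\log N .
\]
Let $p_Q$ be the number of defects in $NQ$ with $R\le|u_x|\le rH$. This region has $O(V)$ sites per unit of height, so $\sum_Qp_Q^2/V\lesssim E_R$. Moreover
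\[
\big|\Delta_Q-\sqrt M\,Y(\one_Q)\big|\lesssim p_Q+E_R/(rH)+Ve^{-R}+1 .
\]
Since $E_R\lesssim h=o(MH^2)$, Lemma~\ref{L:far} gives
\[
\Ent\mu[f|\mathcal F]\lesssim\eps(h+\cD)+\E_f\sum_QY\big(\one_Q/\|\one_Q\|\big)^2 .
\]
The functions $\one_Q/\|\one_Q\|$ are orthonormal in $L^2(\Sigma)$. Expand them on $\varphi_0,\dots,\varphi_J$ and apply \eqref{typY} to the remainders. By Bessel's inequality, if $J$ is large in terms of $r$ and $\eps$, the last sum is at most $2\sum_{j\le J}Y(\varphi_j)^2+\eps h$ on a typical set.

To prove (a), it remains to show that the second term of \eqref{chain} is at most $\eps(h+\cD)$ when $r$ is small. There are three cases.

\medskip\noindent\emph{Small amplitude: $A\to0$.}
Here $R\le2K|\log A|$, so that $R^3=o(rH)$ and $h=o(VR^{2-2d})$. By \eqref{unbalanced}, it is typical that all the cells are balanced, and Lemma~\ref{L:cell} applies. Its first term involves $O(V)$ displacement vectors of length $O(rN)$. Its second term involves $O(VR^{3-2d})$ vectors of length at most $rN/R^2$. Summing over the disjoint cells and using \eqref{move}, we obtain the bound $Cr^2\cD$.

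\medskip\noindent\emph{Amplitude of order one.}
Here $R$ is bounded. If the density of particles in $S_Q$ is outside $[\delta,1-\delta]$, we use $\Ent_{\mu_Q}f\le\mu_Q[f]\log(1/\min\mu_Q)$. These cells contribute at most $C(R)\delta\log(1/\delta)M$, which is at most $\eps h$ for $\delta$ small. For the other cells, $\mu_Q$ is the canonical measure of heights shifted by at most $C(R,\delta)$. Lemma~\ref{L:lsi} and \eqref{move} bound their contribution by $C(R,\delta)r^2\cD$.

\medskip\noindent\emph{Large amplitude: $A\to\infty$.}
We use $\mu[\Ent_{\mu_Q}f]\le\E_f[-\log\mu_Q(\eta)]$. Suppose that $S_Q$ contains $n\geq1$ particles, and let $s$ be the height of its $n$-th lowest site. Let $p$ be the number of particles outside the $n$ lowest sites, which is also the number of holes among them. Comparing $\mu_Q$ with the product measure with densities $\rho(u_x-s)$, we get $-\log\mu_Q(\eta)\lesssim Rp+V$.

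Fix $\delta>0$, and let $I_Q$ count the pairs in $S_Q$ with $\eta_x=1$, $\eta_y=0$ and $u_x-u_y\ge\delta R$. All but $C\delta RV$ of the $p$ particles are above $s+\delta R$, so $I_Q\ge p(p-C\delta RV)$. Hence
\[
-\log\mu_Q(\eta)\lesssim\delta R^2V+I_Q/(\delta V).
\]
These pairs involve $O(RV)$ displacement vectors of length $O(rN)$. By \eqref{inv}, \eqref{move} and Lemma~\ref{L:surface},
\begin{equation}\label{large}
\sum_Q\E_f[-\log\mu_Q(\eta)]\lesssim\big(\delta+\delta^{-1}e^{-\delta R}\big)R^2M+\delta^{-1}rR\sqrt{\cD\big(M+\cD/H^2\big)} .
\end{equation}
Here $R^2M\le4K^2h$ and $R\le H$. We choose $\delta$ and then $r$ small. This proves (a), after renaming $\eps$.

\medskip
The proof of \eqref{large} makes no assumption on the support of $f$. It applies to the single set $\Lambda$, with $r=1$ and $R=CH$, and this gives (c).

For (b), take $h=N^{\delta_0}$, $R=5h$, and the single cell $\{x\in\Lambda:|u_x|<R\}$. If $\delta_0$ is small, then $R^3=o(H)$, and it is typical that the cell is balanced and that there is no defect outside it. The first term of \eqref{chain} is then $o(1)$. The second is $O(\cD)$, as in the case of small amplitude.\qed

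\section{Motion of the free surface}\label{S:motion}

Fix an admissible $h$. For a sequence $\Psi$ of functions of the configuration, let $\|\Psi\|_*$ be the infimum of the numbers $c$ for which there is a typical set $\cG$ such that
\[
|\E_f\Psi|\le c\big(\sqrt h+\cD(f)/\sqrt h\big)
\]
for $N$ large and all densities $f$ supported in $\cG$. This is a seminorm, and $\|Y(\phi)\|_*\lesssim\|\phi\|$ by \eqref{typY}.

\begin{proposition}\label{P:eigen}
For all $j\ge1$ and $\eps>0$, there are functions $\Phi$ and a constant $C$ such that $|\nabla_e\Phi|\le C/(N\sqrt M)$ for all $e$, the set $\{|\Phi-Y(\varphi_j)|\le\eps\sqrt h\}$ is typical, and $\|N^2\cL\Phi+\lambda_jY(\varphi_j)\|_*<\eps$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Th:motion}]
The Feynman--Kac bound~\cite[App.~1]{KL}, applied to the process killed outside a set $\cG$, reads
\[
\E_\mu\Big[e^{\int_0^tU(\eta_s)ds};\ \eta_s\in\cG\text{ for all }s\le t\Big]\le\exp\Big(t\sup_f\big(\E_fU-\cD(f)\big)\Big),
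\]
where $f$ ranges over the densities supported in $\cG$. Let $\Psi=N^2\cL\Phi+\lambda_jY(\varphi_j)$ and $U=\pm\sqrt h\,\Psi/\eps$. On a typical set, the supremum is at most $h$. Under $\P_\iota$, we thus have $|\int_0^t\Psi\,ds|\le(T+2)\eps\sqrt h$ with probability $1-O(e^{-h})$, for each $t\le T$. As $\Psi$ is polynomially bounded, a union bound over a fine grid makes this uniform in $t$.

Let $\cN$ be the number of discordant edges. By Lemma~\ref{L:surface}, $\E_f\cN\le C(M+\cD/H^2)$ for all $f$. The same bound, with $U=H^2\cN/C$ and no killing, shows that $\int_0^T\cN\,ds\le2CTM$ with $\P_\iota$-probability at least $1-e^{h-TMH^2}$. On this event the Dynkin martingale of $\Phi$ has a bounded bracket. Its jumps are $O(h^{-1/2})$. By Freedman's inequality~\cite{Fre}, its supremum norm on $[0,T]$ is at most $\eps\sqrt h$ with probability $1-O(e^{-ch})$.

Altogether, with probability $1-O(e^{-ch})$,
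\[
\sup_{t\le T}\Big|Y_t(\varphi_j)-Y_0(\varphi_j)+\lambda_j\int_0^tY_s(\varphi_j)ds\Big|\le(T+6)\eps\sqrt h .
\]
We conclude by Gr\"onwall's lemma, since $\eps$ is arbitrary.
\end{proof}

\subsection{The replacement lemma}

We first control sums of currents. For every continuous $\psi\ge0$ and every $\eps>0$, the densities supported in a suitable typical set satisfy
\begin{equation}\label{curbound}
\frac N{\sqrt M}\sum_e\psi(e/N)\|\nabla_ef\|_1\le(C\|\psi\|+\eps)\big(\sqrt h+\cD/\sqrt h\big).
\end{equation}
Indeed, the left side is $\lesssim(\cD M^{-1}\sum_e\psi(e/N)^2m_e)^{1/2}$. Cover a neighbourhood of $N\Sigma$ by small macroscopic cubes. We use the first bound of Lemma~\ref{L:surface} in these cubes, and the second one, with Lemma~\ref{L:far}, outside them. For any $\eps'>0$ this gives
\[
\frac1M\sum_e\psi(e/N)^2m_e\le C\|\psi\|^2+\eps'+C(\psi,\eps')\frac{h+\cD}{MH^2},
\]
and \eqref{curbound} follows from $h=o(MH^2)$.

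For a continuous $G$ and $v\in\Z^d\setminus\{0\}$, set
\[
\cJ(G,v)=\frac N{\sqrt M}\sum_{x:\ x,\,x+v\in\Lambda}G(x/N)J_{x,x+v}.
\]
By \eqref{move} and \eqref{curbound}, $\|\cJ(G,v)\|_*\lesssim|v|\,\|G\|$. The same bound holds for any coefficients dominated by $|G(x/N)|$.

\begin{lemma}[Replacement lemma]\label{L:repl}
Assume {\rm(W)} or {\rm(I)}. Then $\sigma$ is positive definite. Let $G\in C_c^\infty((0,1)^d)$, let $w\in\bn^\perp$ be a unit vector, and set $a=\sigma^{-1}w$. For every $\eps>0$ there is a local function $g$ such that
\[
\Big\|\sum_ia_i\cJ(G,\be_i)+N^2\cL\Gamma-Y(\partial_wG)\Big\|_*\le\eps,\qquad\Gamma=\frac1{N\sqrt M}\sum_xG(x/N)\big(\tau_xg-\nu[\tau_xg]\big).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{P:eigen}]
In case (C), the eigenspaces are spanned by the products $\varphi(z)=\prod_{i<d}\cos(\pi j_iz_i)$. The jumps orthogonal to $\be_d$ are symmetric. Hence $\Phi=M^{-1/2}\sum_x\eta_x\prod_{i<d}\cos(\pi j_i(x_i-\frac12)/N)$ is an exact eigenfunction of $-\cL$, with eigenvalue $\sum_i(1-\cos(\pi j_i/N))$. It has the required properties by Lemma~\ref{L:gauss}.

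In the other cases, let $\phi$ be smooth, constant along $\bn$, and within $\eps$ of $\varphi_j$ in $H^1(\Sigma)$. The field $\sigma\nabla\varphi_j$ has zero normal trace, so it is a limit in $H(\Div)$ of smooth fields with compact support~\cite[Ch.~I]{GR}. Given an orthonormal basis $(w_l)$ of $\bn^\perp$, we can therefore find $G_l\in C_c^\infty((0,1)^d)$ such that
\[
\Big\|\sum_lG_lw_l-\sigma\nabla\varphi_j\Big\|+\Big\|\sum_l\partial_{w_l}G_l+\lambda_j\varphi_j\Big\|\le\eps .
\]
By Taylor's formula, $N^2\cL Y(\phi)-\sum_i\cJ(\partial_i\phi,\be_i)$ has seminorm zero. Consequently
\[
\Big\|N^2\cL Y(\phi)-\sum_{l,i}(\sigma^{-1}w_l)_i\,\cJ(G_l,\be_i)\Big\|_*\lesssim\eps .
\]
Take $\Phi=Y(\phi)+\sum_l\Gamma_l$, where $\Gamma_l$ is given by Lemma~\ref{L:repl} for $(G_l,w_l)$. By Lemma~\ref{L:gauss}, $\Gamma_l=O(\sqrt h/N)$ on a typical set. The three properties follow, with $C\eps$ in place of $\eps$.
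\end{proof}

The next lemma turns currents along almost level vectors into a density gradient. A \emph{$\theta$-frame} for $w$ is a linearly independent family of vectors $v\in\Z^d$ with coefficients $c_v>0$, independent of $N$, such that
\[
\sum_vc_vv=w,\qquad\sum_vc_v|v|\le4d,\qquad|\beta\cdot v|\le\theta\ \text{ for all }v\text{ and $N$ large}.
\]

\begin{lemma}\label{L:frame}
For $\theta$ small enough in terms of $G$, every $\theta$-frame for $w$ satisfies
\[
\Big\|\sum_v2c_v\cJ(G,v)-Y(\partial_wG)\Big\|_*\le C(G)\sqrt\theta .
\]
\end{lemma}

\begin{proof}
Let $\delta=\sqrt\theta$. Follow $\sum_v\lfloor tc_v\rfloor v$ as $t$ goes from $0$ to $\delta N$, performing simultaneous steps one at a time. This gives distinct points $z_0=0,\dots,z_n=y$, with $\lfloor\delta Nc_v\rfloor$ steps equal to $v$, and $y=\delta Nw+O(1)$. Since $\beta\cdot w=0$, we have $|\beta\cdot z_i|\le d\theta$. By Lemma~\ref{L:move}(a),
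\[
\Big|\E_f\Big[J_{x,x+y}-\sum_iJ_{x+z_i,x+z_{i+1}}\Big]\Big|\lesssim\theta\sum_i\|\nabla_{x+z_i,x+z_{i+1}}f\|_1 .
\]
Multiply the bracket by $2G(x/N)/(\delta\sqrt M)$ and sum over $x$. By \eqref{move} and \eqref{curbound}, the result has seminorm at most $C(G)\theta$.

In this sum, the coefficient of $J_{x,x+v}$ is $-2c_vNM^{-1/2}(G(x/N)+O(\delta))$. The short currents therefore add up to $-\sum_v2c_v\cJ(G,v)$, with an error of seminorm at most $C(G)\delta$.

For the long currents, we use \eqref{current} and centre both of its terms under $\nu$. The linear term gives $Y\big((G-G(\cdot-y/N))/\delta\big)$. By Lemma~\ref{L:gauss}, this is within $C(G)\delta$ of $Y(\partial_wG)$ in seminorm. By the same lemma with $B=\{0,y\}$, the quadratic term has seminorm at most $C(G)\theta/\delta$.
\end{proof}

In case (W), the vectors $\mathrm{sgn}(w_i)\be_i$ with coefficients $|w_i|\neq0$ form a $\theta$-frame for every $\theta>0$. Moreover $\|\cJ(G,-\be_i)+\cJ(G,\be_i)\|_*=0$. This proves Lemma~\ref{L:repl} in case (W), with $g=0$.

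\subsection{Fixed asymmetry}

In the rest of this section we assume (I). Then some ratio $\beta_i/\beta_d$ is irrational, and $\beta\cdot\Z^d$ is dense in $\R$.

On $\Z^d$ we use the heights $u_x=u+\beta\cdot x$. By the law of large numbers, $u$ is $\bar\nu$-almost surely a function of the configuration. The analogue of $\mu_{xy}$ is the measure $\nu^u_{xy}=\chi_x\chi_y\,\nu^u/\nu^u(\eta_x\ne\eta_y)$ on configurations outside $\{x,y\}$. The measure $\bar\nu_{xy}=\int\nu^u_{xy}du$ is finite.

A \emph{form} is a shift-covariant family $\omega=(\omega_e)$ with $\omega_e\in L^2(\bar\nu_e)$, extended antisymmetrically to reversed edges. Forms make up a Hilbert space, with $\|\omega\|^2=\sum_i\bar\nu_{0\be_i}[\omega_{0\be_i}^2]$, in which local forms are dense. For a local function $g$, let $dg$ be the form $(\sum_x\nabla_e\tau_xg)_e$, and let $\mathbb G$ be the closure of these forms. Let $\omega^a$ be the constant form $\omega^a_{0\be_i}=a_i$. Then \eqref{GK} says that $a\cdot\sigma a=\|\bar\omega^a\|^2$, where $\bar\omega^a$ is the projection of $\omega^a$ on $\mathbb G^\perp$.

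A form is \emph{closed} if its sum along every closed chain of jumps vanishes almost everywhere. For a closed form, $\omega_{xy}(\xi)$ denotes its sum along any chain of jumps from $\xi x$ to $\xi y$. The following analogue of Varadhan's theorem is proved in Section~\ref{S:closed}.

\begin{proposition}\label{P:closed}
The space of closed forms is $\mathbb G+\{\omega^a:a\in\bn^\perp\}$.
\end{proposition}

We also need a one-sided form of local equilibrium.

\begin{lemma}\label{L:loceq}
Let $X\ge0$ be a local function that vanishes unless a given edge is discordant. Let $\Lambda'\subset\Lambda$ be at macroscopic distance from the walls. For all $\eps>0$ and all densities $f$,
\[
\sum_{x\in\Lambda'}\E_f\tau_xX\lesssim(\bar\nu[X]+\eps)M+C(X,\eps)\,\cD/H^2 .
\]
\end{lemma}

\begin{proof}
Let $B\subset B'$ be concentric cubes of sides $\ell$ and $3\ell$, and let $\cN'$ count the discordant edges of $B'$. We claim that, if $\ell$ is large, every canonical measure $\mu'$ on $B'$ satisfies
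\begin{equation}\label{canon}
\mu'\Big[\sum_{x\in B}\tau_xX\Big]\lesssim(\bar\nu[X]+\eps)\,\mu'[\cN'].
\end{equation}
This is trivial if $B'$ is full or empty. Otherwise, choose $u$ such that the number of particles in $B'$ is its mean under $\nu^u$. If the hyperplane of height zero is at distance more than $\ell/2$ from $B$, the left side is exponentially small in $\ell$, while $\cN'\ge1$.

If the hyperplane is closer, then $B'$ has $\gtrsim\ell^d$ particles and $\gtrsim\ell^d$ holes, so $\cN'\gtrsim\ell^{d-1}$ by isoperimetry. The variance of the number of particles under $\nu^u$ is large, so the bounds on atoms give $\mu'[\tau_xX]\lesssim\nu^{u_x}[X]$. Sum this over the full columns that meet $B$. By Weyl's equidistribution theorem, the result is $\ell^{d-1}(\bar\nu[X]/\beta_d+o(1))$, uniformly in $u$. This proves \eqref{canon}.

Let $\bar g$ be the mean of $\sqrt f$ given the configuration outside $B'$. By the Poincar\'e inequality on a finite set, $\mu[(\sqrt f-\bar g)^2]\le C(\ell)\sum_{e\subset B'}D_e$. Up to such an error and a factor $2$, we can replace $f$ by $\bar g^2$, apply \eqref{canon}, and return to $f$. We then sum over cubes $B$ that tile a neighbourhood of $\Lambda'$, and we apply Lemma~\ref{L:surface}.
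\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:repl} in case {\rm(I)}]
We first construct $\theta$-frames with $\sum_vc_v\le\theta$. By density, every point of $\bn^\perp$ is within distance $C(\theta)$ of a lattice vector with $\beta\cdot v\in(0,\theta)$, and of one with $\beta\cdot v\in(-\theta,0)$. Apply this to the vertices of a regular simplex of $\bn^\perp$ with centre $\ell w$ and size $\sqrt\ell$. For $\ell$ large, $\ell w$ is in the convex hull of the resulting vectors, and they satisfy $|v|\le2\ell$ and $v\cdot w\ge\ell/2$. Carath\'eodory's theorem for cones extracts a frame, with $\sum_vc_v\le2/\ell$.

For $|\beta\cdot v|\le1$, Lemma~\ref{L:move}(a) along $\gamma_{x,x+v}$ gives
\[
\mu_{x,x+v}[\nabla_{x,x+v}f]=\sum_{e\in\gamma_{x,x+v}}\mu_e[\Theta^{x,v}_e\nabla_ef].
\]
The $\Theta_e^{x,v}$ are, up to sign, ratios of weights. They are local, uniformly bounded, shift-covariant, and independent of $N$ and $k$. Thus $\Theta^v=\sum_x\Theta^{x,v}$ is a local form of norm $O(|v|)$, and $\langle\Theta^v,\omega\rangle=\bar\nu_{0v}[\omega_{0v}]$ for every closed $\omega$.

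Let $\Theta_\theta=\sum_v2c_v\Theta^v$ for the frame above. These forms are bounded in norm. Now $(dg)_{0v}$ is bounded uniformly in $v$, $\omega^a_{0v}=a\cdot v$, and the mass of $\bar\nu_{0v}$ tends to $\frac12\int\chi=\frac12$ as $\beta\cdot v\to0$. Therefore, as $\theta\to0$,
\[
\langle\Theta_\theta,\omega\rangle\to0\quad(\omega\in\mathbb G),\qquad\langle\Theta_\theta,\omega^{a'}\rangle\to a'\cdot w\quad(a'\in\bn^\perp).
\]
In particular $|a'\cdot w|\lesssim\|\bar\omega^{a'}\|$, so $\sigma$ is positive definite. By Proposition~\ref{P:closed}, the projection of $\Theta_\theta$ on the closed forms converges weakly to $\bar\omega^a$, where $a=\sigma^{-1}w$. By Mazur's lemma, convex combinations converge strongly.

Take a closed chain of jumps in a finite set $B$, starting from a given pattern. Sum $\omega$ along the chain, and integrate under $\bar\nu$ over the configurations that show this pattern in $B$. As above, the result is $\langle\mathcal C,\omega\rangle$ for a local form $\mathcal C=\sum_x\mathcal C^x$. In finite volume, $\sum_e\mu_e[\mathcal C^x_e\nabla_ef]=0$ whenever $x+B\subset\Lambda$. The closed forms are exactly the forms orthogonal to all these $\mathcal C$.

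For any $\eps'>0$, we can therefore find a local $g$, a convex combination $\Theta$ of forms $\Theta_\theta$ with $\theta\le\eps'^2$, and a finite linear combination $\mathcal C$ of the forms just defined, such that the local form
\[
\Xi=\omega^a+dg-\Theta-\mathcal C
\]
has norm at most $\eps'$. Let $\Psi$ be the corresponding convex combination of the sums $\sum_v2c_v\cJ(G,v)$. By Lemma~\ref{L:frame}, $\|\Psi-Y(\partial_wG)\|_*\le C(G)\eps'$. Since $G$ is smooth,
\[
\E_f\Big[\sum_ia_i\cJ(G,\be_i)+N^2\cL\Gamma-\Psi\Big]=-\frac N{\sqrt M}\sum_e\mu_e\Big[\big(G(e/N)\,\Xi_e+O(1/N)\big)\nabla_ef\Big].
\]
The $O(1/N)$ term is negligible by \eqref{curbound}. For the main term, we use the Cauchy--Schwarz inequality and Lemma~\ref{L:loceq}, with $X=\Xi_{0\be_i}^2\one_{\eta_0\ne\eta_{\be_i}}$. This bounds it by $C(G)\sqrt\cD\,\big(\eps'^2+C'\cD/(MH^2)\big)^{1/2}$, where $C'$ does not depend on $N$. The bracket on the left thus has seminorm at most $C(G)\eps'$.
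\end{proof}

\subsection{Closed forms}\label{S:closed}

We prove Proposition~\ref{P:closed}. The forms $dg$ and $\omega^a$ are closed. Conversely, let $\omega$ be closed. Lemma~\ref{L:move} applies to $\omega_{xy}$ and $\nu^u_{xy}$, with the same proof. We write $\|\cdot\|_u$ for the norm of $L^2(\nu^u_{xy})$. The word \emph{locally} refers to the norms of $L^2(\int_{-t}^t\nu^udu)$, $t>0$.

\medskip\noindent\emph{Step 1: long jumps are asymptotically linear.}
In this step $\beta\cdot v$ ranges over an arbitrary bounded set. Write $\omega_{0v}=\sum_i\omega_{z_iz_{i+1}}\circ s_i$ along $\gamma_{0v}$, as in Lemma~\ref{L:move}(a). The right side makes sense for every form $\omega'$, closed or not, and it is locally $O(|v|\,\|\omega'\|)$. If $\omega'$ is local, its $i$-th term depends only on sites at bounded distance from $z_i$. The sum then has variance $O(|v|)$ under $\nu^u$, and its mean is $O(|v|)$-Lipschitz in $u$.

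Approximate $\omega$ by local forms. We find that every sequence $\omega_{0v}/|v|$ with $|v|\to\infty$ has a subsequence converging locally to a function of $u$ alone. Two applications of \eqref{triangle} show that $\omega_{\be_i,\be_i+v}$ equals $\omega_{0v}$, composed with a relabelling of bounded density, up to a term that is locally $O(1)$. The limit is thus invariant under the translations by $\beta_i$. By density, it is constant.

Consequently $\omega_{0v}=c(v)+o(|v|)$ locally, for numbers $c(v)=O(|v|)$. By \eqref{triangle}, $c(v+v')=c(v)+c(v')+o(\ell)$ when $|v|,|v'|=O(\ell)$. By the Arzel\`a--Ascoli theorem, along a sequence $\ell\to\infty$ the functions $v/\ell\mapsto c(v)/\ell$ converge to a continuous additive function on $\bn^\perp$. This function is $z\mapsto a\cdot z$ for some $a\in\bn^\perp$. After subtracting $\omega^a$ from $\omega$, we have along this sequence
\begin{equation}\label{sublinear}
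\omega_{0v}=o(\ell)\quad\text{locally, uniformly over }|v|=O(\ell)\text{ with }\beta\cdot v=O(1).
\end{equation}
We show that $\omega\in\mathbb G$.

\medskip\noindent\emph{Step 2: a small potential.}
In Steps 2 and 3, $\int$ without bounds denotes integration over $u\in[0,\beta_d)$. For $F\ge0$, summing column by column gives
\begin{equation}\label{columns}
\int\sum_{|x|\le4\ell}F(u_x)\lesssim\ell^{d-1}\int_\R F .
\end{equation}
Let $R=\log^2\ell$ and $S=\{x:|x|\le3\ell,\ |u_x|<R\}$. Since $\omega$ is closed, there is a function $U_0$ of $u$ and of the configuration in $S$ such that $\nabla_{xy}U_0=\nu^u[\omega_{xy}\mid\xi\cap S]$ for $x,y\in S$. We take it centred given the number of particles in $S$.

Recall that $\Var g\le\Ent(g^2)$ for $g\ge0$. By Lemma~\ref{L:lsi}, $\int\nu^u[U_0^2;\text{balanced}]=O(\ell^{3d})$. By \eqref{unbalanced}, the unbalanced configurations have probability smaller than any power of $\ell$. Truncating $U_0$ at $\pm\ell^{3d}$ therefore changes it on a set of measure $o(1)$, and does not increase its gradients. Let $U$ be the truncated function, centred again given the number of particles.

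Apply Lemma~\ref{L:cell} to $(U+2\ell^{3d})\one_{\rm balanced}$. The indicator causes negligible errors. The first term of that lemma is $o(\ell^{d+1})$, by \eqref{sublinear}. The second is $O(\ell^{d+1}/R)$, by Lemma~\ref{L:move}(b) and \eqref{columns}. Hence
\begin{equation}\label{smallU}
\int\nu^u[U^2]=o(\ell^{d+1}).
\end{equation}
We also have
\begin{equation}\label{gradU}
\int\sum_{|e|\le2\ell}\|\nabla_eU-\omega_e\|_u^2=o(\ell^{d-1}),
\end{equation}
where $|e|$ is the norm of the first end of $e$. To see this, fix $t$. Each of the $O(t\ell^{d-1})$ edges with $|u_e|\le t$ contributes $o(1)$, uniformly, by martingale convergence and uniform integrability. The other edges inside $S$ satisfy $\|\nabla_eU\|_u\le\|\omega_e\|_u$. For the remaining edges, $\|\nabla_eU\|_u^2\lesssim\ell^{6d}e^{-R}$. We use \eqref{columns} and let $t\to\infty$.

\medskip\noindent\emph{Step 3: localisation.}
Expand $U=\sum_B\hat U(B)\bar\eta_B$ in the orthonormal basis $\bar\eta_B=\prod_{z\in B}(\eta_z-\rho_z)/\sqrt{\chi_z}$ of $L^2(\nu^u)$. Let $\kappa(t)=(2-t)_+\wedge1$, and set
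\[
g=\sum_B\fm(B)\hat U(B)\bar\eta_B,\qquad\fm(B)=\kappa\Big(\frac1\ell\log\sum_{z\in B}\exp|z|\Big).
\]
For $e=(x,y)$, let $\fm_e$ act on functions of the configuration outside $e$ by multiplying $\bar\eta_B$ by $\fm(B\cup x)$. It is a contraction, and it vanishes if $|e|\ge2\ell$. Since $\nabla_e\bar\eta_B$ is a multiple of $\bar\eta_{B\setminus e}$, and is zero if $B\cap e=\emptyset$, we have
\[
\nabla_eg=\fm_e\nabla_eU+\nabla_eg_e,\qquad g_e=\sum_{B\cap e\ne\emptyset}\big(\fm(B)-\fm((B\setminus e)\cup x)\big)\hat U(B)\bar\eta_B .
\]
The difference of multipliers in $g_e$ is $\lesssim\ell^{-1}\sum_{z\in B\cap e}\exp|z|\big/\sum_{z\in B}\exp|z|$. For each $B$, the squares of these bounds sum to $O(\ell^{-2})$ over all edges. Hence $\sum_e\|\nabla_eg_e\|_u^2\lesssim\ell^{-2}\nu^u[U^2]$.

On functions of a fixed neighbourhood of $e$, the operator $\fm_e$ differs from the number $\kappa(|e|/\ell)$ by $O(1/\ell)$. Approximating $\omega$ by local forms, and using \eqref{columns}, \eqref{smallU} and \eqref{gradU}, we obtain
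\[
\int\sum_e\big\|\nabla_eg-\kappa(|e|/\ell)\,\omega_e\big\|_u^2=o(\ell^{d-1}).
\]
Set $g=0$ for $u\notin[0,\beta_d)$, and define $dg$ as before. For each $u$, only one translate of $g$ per column contributes to $dg$. By the Cauchy--Schwarz inequality, $\|dg-n_\ell\omega\|=o(\ell^{d-1})$, where $n_\ell(u)=\sum_x\kappa(|x|/\ell)\one_{0\le u_x<\beta_d}$. The ratio $n_\ell/\ell^{d-1}$ converges boundedly to a positive constant. So $\omega$ is a limit of forms $dg$, where $g(u,\eta)$ is local in $\eta$ but still depends on $u$.

\medskip\noindent\emph{Step 4: removing $u$.}
By density we may assume that $g$ is smooth and compactly supported in $u$. Let $R$ now be a large constant, and let $\hat\rho$ be the density of particles in
\[
B_L=\big\{x:\ \max_{i<d}|x_i|\le L,\ |\beta\cdot x|\le R\big\}.
\]
By equidistribution, $\hat\rho$ converges under $\nu^u$, as $L\to\infty$, to $\bar\rho(u)=\frac1{2R}\int_{-R}^R\rho(u+s)ds$. The convergence is in probability and locally uniform in $u$. The function $\hat g(\eta)=g(\bar\rho^{-1}(\hat\rho),\eta)$ is local, and it is $O(R)$-Lipschitz in $\hat\rho$.

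Fix an edge $e$ at the origin. The part of $(d\hat g)_e$ that comes from the second argument of $g$ converges boundedly in probability to $(dg)_e$. The rest comes from the translates $x+B_L$ whose boundary is crossed by $e$, and each of them contributes $O(R/|B_L|)=O(L^{1-d})$. There are $O(RL^{d-2})$ lateral crossings, which are negligible. There are $O(L^{d-1})$ crossings of the top or the bottom, and for these $u_x=u\pm R+O(1)$. If $|u|\le R/2$, each of them contributes zero with probability tending to one. Therefore $\limsup_L\|d\hat g-dg\|^2\le C(g)\int_{|u|>R/2}\chi(u)du$. Letting $R\to\infty$ gives $dg\in\mathbb G$, and hence $\omega\in\mathbb G$.\qed

\section{Appendix}

\subsection{Moving a particle}

For bounded fields, the $L^2$ bound below is Quastel's moving particle lemma~\cite[Lemma 5.2]{Qua}. We need an unbounded field, and also the exact decomposition in (a).

\begin{lemma}\label{L:move}
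{\rm(a)} Let $z_0,\dots,z_n$ be distinct sites whose heights lie in an interval of length $\theta$. There are relabellings $s_i$ of these sites, mapping configurations outside $\{z_0,z_n\}$ to configurations outside $\{z_i,z_{i+1}\}$, such that
\[
\nabla_{z_0z_n}g=\sum_{i<n}\nabla_{z_iz_{i+1}}g\circ s_i,\qquad e^{-5\theta}\le\frac{\mu_{z_iz_{i+1}}(s_i\xi)}{\mu_{z_0z_n}(\xi)}\le e^{5\theta}.
\]
They depend only on the order of the heights. The value of $s_i\xi$ at $z_j$ is the value of $\xi$ at a site $z_{j'}$ with $j'$ between $i$ and $j$.

{\rm(b)} For all $x\ne y$ and $p\in\{1,2\}$, we have $\|\nabla_{xy}g\|_p\lesssim\sum_{e\in\gamma_{xy}}\|\nabla_eg\|_p$.
\end{lemma}

\begin{proof}
For three distinct sites, let $s_{zy}$ move the content of $z$ to $y$. Checking the cases $z\in\xi$ and $z\notin\xi$ gives
\begin{equation}\label{triangle}
\nabla_{xy}g=\nabla_{xz}g\circ s_{zy}+\nabla_{zy}g\circ s_{zx}.
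\end{equation}
For (a), apply this recursively, always splitting at the lowest interior site, and at the first one in case of ties. To reach the pair $(z_i,z_{i+1})$, the right end passes through sites $y_0=z_n,y_1,\dots,y_m=z_{i+1}$, and the content of $y_j$ moves to $y_{j-1}$. The heights of $y_1,\dots,y_m$ are non-decreasing. These moves therefore change $\sum_{z\in\xi}u_z$ by at most $2\theta$. The same holds at the left end, and the weight of the pair itself changes by a factor at most $e^\theta$.

For (b), replace $\mu_{xy}(\xi)$ by $\mu(\xi x)\wedge\mu(\xi y)$, which changes it by a factor at most $2$. If $u_x\le u_z\le u_y$, inspection of the two cases shows that neither relabelling in \eqref{triangle} decreases this weight. Hence $\|\nabla_{xy}g\|_p\le\|\nabla_{xz}g\|_p+\|\nabla_{zy}g\|_p$, with constant one. If $u_x\le u_y\le u_z\le u_y+C$, the same holds with a factor $e^C$.

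Assume $u_x\le u_y$, and cut $\gamma_{xy}$ at the successive records of the height. The two inequalities bound $\|\nabla_{xy}g\|_p$ by a constant times the sum over the pieces, the second being used only for the last piece. The height has bounded oscillation on each piece, so (a) applies.
\end{proof}

\subsection{Logarithmic Sobolev inequalities}\label{A:lsi}

In this subsection $S$ is a finite set of sites with heights $u_x$, and $\nu$ is the corresponding product measure. Entropies and the norms in \eqref{grad} refer to $\mu=\nu(\,\cdot\mid n\text{ particles})$. We write $p_{xy}=\nu(\eta_x\ne\eta_y)$.

For equal heights, the next inequality is that of Lee and Yau~\cite{LY} for the Bernoulli--Laplace model. Our proof uses Ros\'en's Pareto sampling~\cite{Ros}, whose law was compared with $\mu$ in~\cite{BTL}.

\begin{lemma}\label{L:lsi}
Suppose that $n=\sum_S\rho_x$ and $W=\sum_S\chi_x\ge20$. Then, with a universal constant,
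\[
\Ent(g^2)\le\frac CW\sum_{x\ne y}(1+|u_x|)\,p_{xy}\|\nabla_{xy}g\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $X_x$ be independent with $\P(X_x\le s)=\rho(u_x-s)$, and let $\eta^*$ be the set of the $n$ sites with the smallest values. Let $q(s)$ be the probability that exactly $n$ values are below $s$. On this event, the set of the corresponding sites has law $\mu$. Decomposing according to the $n$-th smallest value, we get
\[
\P(\eta^*=\eta)=\mu(\eta)\int q(s)\sum_{x\in\eta}\big(1-\rho(u_x-s)\big)ds\ge\mu(\eta)\,\frac W2\int q(s)e^{-|s|}ds .
\]
Here we used $\sum_{x\in\eta}(1-\rho_x)=\frac12\sum_x|\eta_x-\rho_x|\ge W/2$. Since $\Ent f=\inf_{c>0}\mu[f\log(f/c)-f+c]$ is monotone in the measure, $\frac W2\int qe^{-|s|}\cdot\Ent(g^2)$ is at most the entropy of $g(\eta^*)^2$.

We bound the latter by tensorisation. Fix $x$. Among the other sites, let $\xi$ be the set of the $n-1$ smallest, and let $y$ be the next one, with value $s$. Then $\eta^*=\xi x$ with probability $\rho(u_x-s)$, and $\eta^*=\xi y$ otherwise. The two-point logarithmic Sobolev inequality bounds the entropy in $X_x$ by $C\chi(u_x-s)(1+|u_x-s|)\nabla_{xy}g(\xi)^2$.

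The density of $(y,\xi,s)$, multiplied by $\chi(u_x-s)$, equals $q(s)\mu_{xy}(\xi)$ times the value of $p_{xy}$ for the heights $u-s$. This last factor is at most $e^{2|s|}p_{xy}$. The entropy of $g(\eta^*)^2$ is thus at most $C\int qe^{3|s|}$ times the sum in the statement.

Finally, $\log q$ is maximal at $0$, and $(\log q)''(s)=-\sum_x\chi(u_x-s)\le-We^{-|s|}$. Hence $|(\log q)'|\ge12$ for $|s|\ge1$, and $\int qe^{3|s|}\le C\int qe^{-|s|}$.
\end{proof}

Let now $u$ be an affine function with gradient $\beta$. A \emph{cell of size $\ell$} is a set $S=\{x\in\Z^d\cap\mathcal K:|u_x|<R\}$, where $R\ge\theta_0$, and $\mathcal K$ is convex, has diameter $O(\ell)$, and contains a ball of radius $\gtrsim\ell$ centred at height zero. Assume that $R^3=o(b\ell)$, and set
\[
V=\ell^{d-1}/b,\qquad I=\{z\in S:|u_z|<\theta_0\},\qquad I_x=\{z\in I:|z-x|\le\ell/R^2\}.
\]
Then $|I|\asymp V$. Shrinking the ball towards $x$ shows that $|I_x|\asymp VR^{2-2d}$ for every $x\in S$. A configuration is \emph{balanced} if $|\sum_B(\eta_z-\rho_z)|\le\frac12\sum_B\chi_z$ for $B=S$ and for all $B=I_x$, $x\in S$. By Bernstein's inequality,
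\begin{equation}\label{unbalanced}
\nu(\text{not balanced})\lesssim\ell^d\exp\big(-cVR^{2-2d}\big).
\end{equation}

\begin{lemma}\label{L:cell}
If $g$ vanishes on the configurations that are not balanced, then for every $n$,
\[
\Ent(g^2)\lesssim\frac1V\sum_{z,z'\in I}\|\nabla_{zz'}g\|_2^2+\frac{R^{2d}}V\sum_{x\in S}\sum_{z\in I_x}\|\nabla_{xz}g\|_2^2 ,
\]
with the convention $\nabla_{zz}=0$.
\end{lemma}

\begin{proof}
We may assume that some balanced configuration has $n$ particles. Then $n=\sum_S\rho(u_x-s)$ for some $|s|\le1$. Lemma~\ref{L:lsi}, for the heights $u-s$, gives
\[
\Ent(g^2)\lesssim\frac1V\sum_{x,y}(1+|u_x|)\cT_{xy},\qquad\cT_{xy}=p_{xy}\|\nabla_{xy}g\|_2^2=\frac{\chi_x\chi_y}{\nu(n\text{ particles})}\sum_\xi\nu(\xi)\nabla_{xy}g(\xi)^2 ,
\]
where $\nu(\xi)$ is the marginal outside $\{x,y\}$.

If $\nabla_{xy}g(\xi)\ne0$, then a positive proportion of $I_x\setminus\{x,y\}$ is empty in $\xi$, and a positive proportion is occupied. If $u_x>0$, we apply \eqref{triangle} with an empty site $z\in I_x$. Apart from a common factor, the weight of $\xi$ in $\cT_{xy}$ is $\chi_x\chi_y(1-\rho_z)$. The weights of its images in $\cT_{xz}$ and $\cT_{zy}$ are $\chi_x\chi_z(1-\rho_y)$ and $\chi_z\chi_y(1-\rho_x)$. If $u_x\le0$, we use an occupied site $z$, and $1-\rho$ is replaced by $\rho$ in these weights. As $\chi_z\asymp1$, both cases give
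\[
\cT_{xy}\lesssim\frac1{|I_x|}\sum_{z\in I_x}\big(\cT_{xz}+\chi_x\cT_{zy}\big).
\]
Applying the same bound to $\cT_{yz}$ yields
\[
\cT_{xy}\lesssim\frac1{|I_x||I_y|}\sum_{z\in I_x,\,z'\in I_y}\big(\cT_{xz}+\cT_{yz'}+\chi_x\chi_y\cT_{zz'}\big).
\]
It remains to sum over $x$ and $y$. We use $|S|\lesssim RV$ for the first two terms, and $\sum_{x:\,z\in I_x}(1+|u_x|)\chi_x/|I_x|\lesssim1$ for the third.
\end{proof}

\end{document}
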